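\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\GG}{\mathbb G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cA}{\mathcal A}
\newcommand{\cO}{\mathcal O}
\newcommand{\trdeg}{\operatorname{trdeg}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Spec}{\operatorname{Spec}}

\title[The Painlev\'e property and superintegrability]{The Painlev\'e Property Implies Superintegrability on Moduli Spaces of Flat Connections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a Hamiltonian system on a moduli space of flat $G$-connections is superintegrable as soon as its solutions are meromorphic functions of complex time. It is then a linear flow on a family of semi-abelian varieties. The Hamiltonian is any rational function, and no first integrals are assumed. The simple group $G$, the surface and the boundary conjugacy classes are arbitrary. The same holds for every symplectic form that comes from $K_2$, in particular on cluster varieties. The proof uses the recent log abundance theorem.
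\end{abstract}

\maketitle

\section*{Introduction}

Let $G$ be a connected simple complex algebraic group and $\cM^G_\Sigma$ the moduli space of flat $G$-connections on a compact oriented surface $\Sigma$. Arthamonov and Reshetikhin \cite{AR} attached a superintegrable system on $\cM^G_\Sigma$ to every multicurve and integrated its flows. The solutions are entire functions of complex time. In this paper we go in the opposite direction. We start from an arbitrary Hamiltonian, assume only that its solutions are meromorphic in time, and prove that it is superintegrable.

The idea that meromorphic solutions signal integrability goes back to Kovalevskaya \cite{Kow}, and it has long been a standard way of searching for integrable systems. As a general statement it is false: the first Painlev\'e equation gives a counterexample (Section \ref{sec:sharp}). Our main result says that on moduli spaces of flat connections it is true.

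\begin{theorem}\label{thm:main}
Let $X\subset\cM^G_\Sigma$ be a phase space of dimension $2n$ (Section \ref{sec:phase}). The surface may be closed, and the boundary conjugacy classes are arbitrary. Let $H$ be a nonconstant rational function on $X$, let $J\subset\CC(X)$ be the field of its rational first integrals, and let $B$ be the Poisson center of $J$. The following are equivalent.
\begin{enumerate}[(a)]
\item The initial conditions whose solutions are meromorphic on $\CC$ form a set of positive measure.
\item These initial conditions contain a nonempty Zariski open set.
\item The chain $B\subset J\subset \CC(X)$ is a superintegrable system, that is,
\[
\trdeg B+\trdeg J=2n .
\]
Moreover, the general level set of $J$ is birational to a semi-abelian variety, on which the Hamiltonian vector fields of all elements of $B$ are translation invariant.
\end{enumerate}
\end{theorem}

So for a Hamiltonian that is not superintegrable, almost no solution is meromorphic. The multicurve systems of \cite{AR} are instances of (c) in which the semi-abelian varieties are tori. We show that tori are forced whenever the flow is complete (Corollary \ref{cor:complete}).

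Only one property of the Atiyah--Bott form is used. We say that a rational $2$-form is \emph{of $K_2$ type} if
\begin{equation}\label{eq:K2}
\omega=c\sum_j d\log f_j\wedge d\log g_j
\end{equation}
for a constant $c$ and nonzero rational functions $f_j,g_j$. Such a form has logarithmic poles. Theorem \ref{thm:main} is a particular case of the following.

\begin{theorem}\label{thm:general}
Let $X$ be a complex variety of dimension $2n$ with a generically nondegenerate rational $2$-form $\omega$, and let $H$ be a nonconstant rational function.
\begin{enumerate}[(i)]
\item If $\omega$ is logarithmic, then (a) and (b) are equivalent. They hold if and only if the general level set of $J$ is birational to a semi-abelian variety on which the Hamiltonian vector field of $H$ is translation invariant.
\item If $\omega$ is of $K_2$ type, then (a), (b) and (c) are equivalent.
\end{enumerate}
\end{theorem}

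One step of the proof needs the existence of good minimal models, stated as Theorem \ref{thm:gmm} below. For $n\le2$ the required cases are classical. For larger $n$ we rely on the 2026 preprints \cite{OAIa,OAIb}. The other steps do not use minimal models.

The closest earlier work is of two kinds. Adler and van Moerbeke \cite{AvM} start from a Liouville integrable system and use its Laurent solutions to complete the level sets to abelian varieties. There the integrals are given, while here they have to be produced. Guillot and Rebelo \cite{GR} and Guillot \cite{Gui} showed that on a K\"ahler surface a meromorphic vector field with single-valued solutions is birationally holomorphic or preserves a fibration. For work in higher dimension see \cite{RR}. Adding a divisor for each family of poles, as we do in Section \ref{sec:initial}, is Okamoto's idea of a space of initial conditions \cite{Oka}; see also \cite{HY}. The relation between the Atiyah--Bott form and $K_2$ is known from \cite{FG06}; see also \cite{Pap}. We include a short proof that covers all boundary conditions.

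The paper is organized as follows. Section \ref{sec:prelim} fixes the definitions and states the results we quote. Section \ref{sec:moduli} shows that the Atiyah--Bott form is of $K_2$ type. Section \ref{sec:construction} contains the main construction, which recovers a semi-abelian variety from a volume-preserving flow with meromorphic solutions. In Section \ref{sec:flows} we apply it to Hamiltonian flows and prove both theorems. Section \ref{sec:cases} gives corollaries and examples, and the conclusion lists what remains open.

\section{Superintegrable Systems and the Painlev\'e Property}\label{sec:prelim}

Varieties are complex and irreducible. A \emph{model} of $X$ is a smooth projective variety birational to $X$. Null sets are taken with respect to Lebesgue measure on the smooth locus. We write snc for simple normal crossings.

\subsection{Level sets}\label{sec:level}
Let $J\subset\CC(X)$ be the field of common first integrals of finitely many rational vector fields. It is algebraically closed in $\CC(X)$. So it defines a rational map $f:X\dashrightarrow Z$ with $\CC(Z)=J$ and with irreducible general fibers, the \emph{level sets} of $J$.

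Choose a countable algebraically closed field $k_0$ over which all the data are defined. A fiber is \emph{very general} if its base point lies on no proper subvariety of $Z$ defined over $k_0$. Such points have full measure, and the fibers over them are obtained from the generic fiber by extension of scalars. The field of constants of a set of derivations commutes with extension of scalars. Hence \emph{on a very general level set the vector fields have no nonconstant common rational first integral}.

\subsection{Superintegrable and linearizable systems}
We use the function field version of the definition in \cite{AR}, which goes back to \cite{Nek}. A \emph{superintegrable system} on a symplectic variety of dimension $2n$ is a chain of Poisson subfields $B\subset J\subset\CC(X)$ with $\{B,J\}=0$ and $\trdeg B+\trdeg J=2n$. The Hamiltonian vector field of $H$ is defined by $\iota_{v_H}\omega=dH$.

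A \emph{semi-abelian variety} is an algebraic group that is an extension of an abelian variety by an algebraic torus.

\begin{definition}
A rational vector field $v$ is \emph{linearizable} if some very general level set of its first integrals is birational to a semi-abelian variety on which $v$ is translation invariant.
\end{definition}

By specialization the geometric generic fiber then has the same property. So, after replacing $Z$ by a finite \'etale cover of an open subset, $X$ becomes birational over $Z$ to a semi-abelian scheme $\cA\to Z$, and $v$ becomes a section of its Lie algebra. In particular all general level sets are semi-abelian. In a very general fiber $v$ has no first integrals, so every orbit is Zariski dense and every $v$-invariant rational tensor field is translation invariant.

\subsection{The Painlev\'e property}
Let $x$ be a smooth point of $X$ at which $v$ is regular. The solution through $x$ is \emph{meromorphic} if it extends to a holomorphic map $\gamma_x$ from $\CC$ to a projective closure of $X$. The set of such $x$ is Borel, because meromorphic continuation of a power series is a Borel condition on its coefficients (Hadamard's criterion). We say that $v$ has the \emph{Painlev\'e property} if this set has positive measure. This is a birational notion.

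If $v$ is linearizable, then the solutions through a Zariski open set are images of cosets of one-parameter subgroups, and so they are meromorphic.

\subsection{Logarithmic forms}
A rational $p$-form $\alpha$ is \emph{logarithmic} if it is a section of $\Omega^p(\log\Delta)$ for some snc divisor $\Delta$ on some model. The same then holds on every model, for every snc divisor containing the poles of $\alpha$. The forms $d\log f$ are logarithmic, and so are wedge products of logarithmic forms.

By Deligne \cite[\S3.2]{Del}, a logarithmic $p$-form is closed. If it is regular on a smooth open set $U$, then its class lies in $F^pH^p(U,\CC)$, and this class vanishes only if the form does.

\subsection{Good minimal models}

\begin{theorem}\label{thm:gmm}
Let $\bar Y$ be smooth and projective, and let $D$ be a reduced snc divisor such that $K_{\bar Y}+D$ is linearly equivalent to an effective divisor $E$. Then there is a birational map from $\bar Y$ to a normal projective variety $Y'$ whose inverse contracts no divisor, such that the strict transform $E'$ of $E$ is semiample and $H^0(Y',mE')=H^0(\bar Y,mE)$ for all sufficiently divisible $m$.
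\end{theorem}

Indeed, $(\bar Y,D)$ has a log minimal model by \cite{OAIb}. So a minimal model program with ample scaling terminates \cite[Theorem 4.1]{Bir}, and the resulting nef log canonical divisor is semiample by \cite{OAIa}. In dimension at most three the theorem is classical \cite{KMM}.

\section{Moduli Spaces of Flat Connections}\label{sec:moduli}

\subsection{Phase spaces}\label{sec:phase}
Let $\Sigma$ have genus $g$ and $b\ge0$ boundary components. Fix an invariant nondegenerate form $\langle\,,\rangle$ on the Lie algebra of $G$, and elements $c_1,\dots,c_b\in G$. Let $\mathcal R$ be the set of representations of $\pi_1(\Sigma)$ whose boundary holonomies are conjugate to the $c_i$. Its points are solutions of
\[
\prod_{j=1}^g[p_j,q_j]\prod_{i=1}^b u_ic_iu_i^{-1}=1 .
\]
It carries the $2$-form $\varpi$ of \cite{GHJW,AMM}, which we write following \v Severa \cite{Sev}. For a field $K\supset\CC$ and $p,q\in G(K)$ put
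\[
\tau(p,q)=\tfrac12\langle p^{-1}dp\wedge dq\,q^{-1}\rangle\in\Omega^2_{K/\CC}.
\]
This is a $2$-cocycle. It defines a central extension $\widehat G=G(K)\times\Omega^2_{K/\CC}$ with product $(p,\alpha)(q,\beta)=(pq,\alpha+\beta+\tau(p,q))$. Write $\hat p=(p,0)$. At a $K$-point of $\mathcal R$, the fusion formula of \cite{AMM} reads
\begin{equation}\label{eq:fusion}
\prod_j[\hat p_j,\hat q_j]\prod_i\hat u_i\hat c_i\hat u_i^{-1}=(1,\varpi).
\end{equation}

A \emph{phase space} is a smooth locally closed subvariety $X\subset\cM^G_\Sigma$ with a symplectic form $\omega$, such that $\omega$ pulls back to $\varpi$ on some subvariety of $\mathcal R$ dominating $X$. This is how the Atiyah--Bott form is constructed on symplectic leaves in \cite{GHJW,AMM}. The definition includes the general leaves considered in \cite{AR}, the leaves with special boundary holonomy, and the moduli spaces of closed surfaces.

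\subsection{The symplectic form and $K_2$}

\begin{proposition}\label{prop:K2}
The symplectic form of a phase space is of $K_2$ type.
\end{proposition}

\begin{proof}
Let $K$ be an algebraic closure of $\CC(X)$, and lift the generic point of $X$ to a $K$-point of $\mathcal R$. Then $\omega$ is given by \eqref{eq:fusion}. We may assume that $G$ is simply connected: lifting to the universal cover only adds a constant central factor to the relation, and this does not change the form.

We use Steinberg's results \cite[\S\S6--7]{Ste}. The Steinberg group $\mathrm{St}(K)$ is the universal central extension of $G(K)$. The kernel $N$ of $\mathrm{St}(K)\to G(K)$ is generated by symbols. Since every element of $K$ is a square, every symbol is a commutator of lifts of $\alpha^\vee(s)$ and $\alpha^\vee(t)$, for a coroot $\alpha^\vee$ and $s,t\in K^*$.

Let $\Phi:\mathrm{St}(K)\to\widehat G$ be the homomorphism over $G(K)$. Commutators do not depend on lifts, so $\Phi$ sends such a symbol to
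\[
\tau(\alpha^\vee(s),\alpha^\vee(t))-\tau(\alpha^\vee(t),\alpha^\vee(s))=\langle\alpha^\vee,\alpha^\vee\rangle\,d\log s\wedge d\log t .
\]
The numbers $\langle\alpha^\vee,\alpha^\vee\rangle$ are integer multiples of one constant. So $\Phi(N)$ consists of forms \eqref{eq:K2} with $f_j,g_j\in K^*$.

The cocycle $\tau$ vanishes on $G(\CC)$, and $\mathrm{St}(\CC)$ is perfect. Hence $\Phi$ sends every lift of $c_i$ in $\mathrm{St}(\CC)$ to $\hat c_i$. Choose such lifts, and arbitrary lifts of $p_j,q_j,u_i$. The word in \eqref{eq:fusion} then defines an element of $N$ whose image is $\omega$.

Thus \eqref{eq:K2} holds over a finite Galois extension of $\CC(X)$. Sum it over the Galois group. The sum of the conjugates of a class in $K_2$ is the restriction of its norm, so a positive multiple of $\omega$ has the form \eqref{eq:K2} over $\CC(X)$.
\end{proof}

\section{Main Construction}\label{sec:construction}

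This section proves the following theorem, in which no symplectic structure appears.

\begin{theorem}\label{thm:linear}
Let $Y$ be a variety of dimension $d\ge1$ with a nonzero logarithmic $d$-form $\Omega$. Let $v$ be a rational vector field such that $\eta=\iota_v\Omega$ is logarithmic. Suppose that $v$ has the Painlev\'e property and has no nonconstant rational first integral. Then $Y$ is birational to a semi-abelian variety on which $v$ is translation invariant.
\end{theorem}

Since $\eta$ is closed, $v$ preserves $\Omega$ and the measure $|\Omega|^2$. We first construct a pair $(\bar Y,D)$ such that almost every meromorphic solution avoids $D$. We then show that $K_{\bar Y}+D$ has Kodaira dimension zero. Finally we contract the poles of $v$.

\subsection{The flow on meromorphic solutions}

\begin{lemma}\label{lem:flow}
Let $U$ be a smooth variety with a regular vector field. Let $\mu$ be a measure with smooth positive density that is preserved by the local complex flow. Let $P\subset U$ be a Borel set of points with meromorphic solutions, such that $\gamma_x(\CC)\cap U\subset P$ for all $x\in P$. Then for every Borel function $u\ge0$ on $U$ and every $r>0$,
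\[
\int_P\Big(\int_{|t|<r}u(\gamma_x(t))\,d^2t\Big)\,d\mu(x)=\pi r^2\int_Pu\,d\mu .
\]
\end{lemma}

\begin{proof}
For $x\in P$ the set of times with $\gamma_x(t)\notin U$ is discrete. Put $P_t=\{x\in P:\gamma_x(t)\in U\}$. The map $\phi_t(x)=\gamma_x(t)$ is a bijection from $P_t$ to $P_{-t}$.

Given $x\in P_t$, join $0$ to $t$ by a polygonal path that avoids the discrete set and whose intermediate vertices lie in $\QQ(i)$. The flow along this path is a measure-preserving biholomorphism on an open set containing $x$, and it agrees with $\phi_t$ on the points of $P$ in that set. There are countably many such paths, so $\phi_t$ preserves $\mu$. By Fubini's theorem, $P\setminus P_{t}$ and $P\setminus P_{-t}$ are null for almost every $t$. Now integrate over $t$.
\end{proof}

\subsection{The space of initial conditions}\label{sec:initial}
Call a pair $(\bar Y,\Delta)$ \emph{adapted} if $\bar Y$ is a model of $Y$ and $\Delta=\sum\Delta_i$ is an snc divisor containing the zeros and poles of $\Omega$ and the poles of $\eta$. A \emph{stratum} is a component of an intersection of some of the $\Delta_i$.

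We identify a prime divisor $w$ on any model with its valuation, and put
\[
a(w)=1+\ord_w\Omega\ge0,\qquad a_i=a(\Delta_i).
\]
Near a point lying exactly on $\Delta_1,\dots,\Delta_s$ there are algebraic local coordinates $z_1,\dots,z_s,y_1,\dots,y_{d-s}$ with $\Delta_i=\{z_i=0\}$. Write $z^a=\prod z_i^{a_i}$. Then
\begin{equation}\label{eq:local}
\Omega=(\text{unit})\cdot z^a\,\frac{dz_1}{z_1}\wedge\dots\wedge\frac{dz_s}{z_s}\wedge dy_1\wedge\dots\wedge dy_{d-s},\qquad v=z^{-a}\xi .
\end{equation}
Here $\xi$ is regular and tangent to $\Delta$, because $\eta$ is logarithmic. If the center of $w$ lies exactly on $\Delta_1,\dots,\Delta_s$, then
\begin{equation}\label{eq:disc}
a(w)=\ell_\Delta(w)+\sum_i a_i\,w(z_i),
\end{equation}
where $\ell_\Delta(w)$ is the log discrepancy of $w$ for the pair $(\bar Y,\Delta)$. It is a nonnegative integer. It vanishes only if the center of $w$ is a stratum and $w$ is monomial in the $z_i$ \cite[\S5]{JM}.

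Call $w$ \emph{transversal} if, at its generic point, $v$ is regular and not tangent to $w$. Let $z$ be a uniformizer of such a $w$. For every nonzero rational function $F$,
\begin{equation}\label{eq:logder}
\frac{v(F)}{F}=w(F)\,\frac{v(z)}{z}+(\text{regular at }w).
\end{equation}
Applying this to the coefficient of $\Omega$ in the identity $L_v\Omega=0$ gives $a(w)=1$.

\begin{lemma}\label{lem:finite}
There is an adapted pair $(\bar Y,\Delta)$ such that no transversal divisor is exceptional over $\bar Y$.
\end{lemma}

\begin{proof}
Start with any adapted pair. It suffices to show that only finitely many transversal divisors $w$ are exceptional over it, since we can then pass to a higher model on which all of them appear.

Let $W$ be the center of such a $w$. Use the coordinates \eqref{eq:local} at a general point of $W$, and put $k_i=w(z_i)>0$. If $s=0$, then $a(w)\ge\operatorname{codim}W\ge2$, which is impossible. So $s\ge1$. By \eqref{eq:logder} the regular function $\xi(z_1)/z_1$ has order $\sum a_ik_i-1$ along $w$. Hence $\sum a_ik_i\ge1$. Since $a(w)=1$, formula \eqref{eq:disc} gives $\ell_\Delta(w)=0$ and $\sum a_ik_i=1$.

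So $W$ is a stratum and $w$ is monomial. After renumbering, $a_1=k_1=1$ and $a_i=0$ for $i>1$. Now $z_1$ is a uniformizer of $w$ and $\xi=z_1v$. By \eqref{eq:logder},
\[
\big(\xi(z_i)/z_i\big)\big|_W=k_i\,\big(\xi(z_1)/z_1\big)\big|_W\ne0 .
\]
Thus $W$ determines the $k_i$, and so it determines $w$. There are finitely many strata.
\end{proof}

Fix such a pair. Let $D$ be the union of the components of $\Delta$ that are not transversal, and put
\[
E=\operatorname{div}\Omega+D=\sum_{\Delta_i\subset D}a_i\Delta_i .
\]
Then $K_{\bar Y}+D\sim E\ge0$. By \eqref{eq:local}, the field $v$ is regular at the generic point of every prime divisor outside $E$. So \emph{$v$ is regular on $\bar Y\setminus E$}. Let $P\subset\bar Y\setminus\Delta$ be the set of points with meromorphic solutions, and let $\mu=|\Omega|^2$.

\begin{lemma}\label{lem:avoid}
For almost every $x\in P$ the curve $\gamma_x:\CC\to\bar Y$ avoids $D$.
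\end{lemma}

\begin{proof}
Suppose that $\gamma_x(t_0)$ lies exactly on $\Delta_1,\dots,\Delta_s$, with $s\geq1$, and let $W$ be the corresponding stratum. Let $k_i\ge1$ be the order of $z_i\circ\gamma_x$ at $t_0$. There are countably many possibilities for $W$, for $k=(k_i)$ and for a small coordinate chart, so we fix them. Put $m=\sum a_ik_i$.

Let $N$ be a compact subset of $W$ in the chart. For an integer $C$ and small $\epsilon>0$ define
\[
T_\epsilon=\big\{C^{-1}\epsilon^{k_i}\le|z_i|\le C\epsilon^{k_i}\text{ for all }i,\quad\operatorname{dist}(y,N)\le C\epsilon\big\}.
\]
If $\gamma_x(t_0)\in N$, then for some $C>|t_0|+1$ we have $\gamma_x(t)\in T_\epsilon$ whenever $\epsilon/2<|t-t_0|<\epsilon<1/C$. Apply Lemma \ref{lem:flow} to the indicator function of $T_\epsilon$, with $r=C$. It shows that the set of $x$ having this property for a given $C$ has outer measure at most $\frac43C^2\epsilon^{-2}\mu(T_\epsilon)$. By \eqref{eq:local},
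\[
\mu(T_\epsilon)=O\big(\epsilon^{2m}\operatorname{vol}\{y:\operatorname{dist}(y,N)\le C\epsilon\}\big).
\]
Let $\epsilon\to0$. We find that the set of such $x$ is null if $m\ge2$. It is also null if $m=1$ and $N$ is null in $W$.

The case $m=0$ does not occur. In that case $v=\xi$, so the logarithmic derivative of $z_1\circ\gamma_x$ would be bounded near $t_0$.

It remains to treat $m=1$. Say $a_1=k_1=1$ and $a_i=0$ for $i>1$, so that $\xi=z_1v$. Along $\gamma_x$ we have $\xi(z_i)/z_i=z_1\dot z_i/z_i$ and $\xi(y_j)=z_1\dot y_j$. Letting $t\to t_0$, we see that $\gamma_x(t_0)$ satisfies
\begin{equation}\label{eq:balance}
\xi(z_i)/z_i=k_i\,\xi(z_1)/z_1\ne0\ \text{ for all }i,\qquad \xi(y_j)=0\ \text{ for all }j.
\end{equation}
If \eqref{eq:balance} fails at the generic point of $W$, then its solutions lie in a countable union of compact null subsets of $W$, and the corresponding $x$ form a null set.

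Suppose that \eqref{eq:balance} holds at the generic point of $W$. Let $w$ be the monomial valuation with weights $k$. Coordinates at its generic point are $z_1$, the functions $z_i'=z_i/z_1^{k_i}$ for $i>1$, and the $y_j$. We have
\[
v(z_1)=\frac{\xi(z_1)}{z_1},\qquad
\frac{v(z_i')}{z_i'}=\frac1{z_1}\Big(\frac{\xi(z_i)}{z_i}-k_i\frac{\xi(z_1)}{z_1}\Big),\qquad
v(y_j)=\frac{\xi(y_j)}{z_1}.
\]
By \eqref{eq:balance} the first function is a unit at $w$ and the others are regular. So $w$ is transversal. By Lemma \ref{lem:finite} it is not exceptional, so $s=1$ and $w=\Delta_1$. Hence $\gamma_x(t_0)\notin D$.
\end{proof}

\subsection{Pluricanonical sections are first integrals}
Put
\[
R=\cO(\bar Y\setminus E)=\bigcup_mH^0(\bar Y,mE).
\]
Since $v$ is regular outside $E$, it preserves $R$.

\begin{lemma}\label{lem:liouville}
$R=\CC$.
\end{lemma}

\begin{proof}
Suppose not. Choose a finitely generated subalgebra $R_0\subset R$ with the same field of fractions. Let $S=\Spec R_0$, and let $\bar S$ be a projective closure. Then $v$ descends to a rational vector field $v_S$ on $S$. We will construct a $v_S$-invariant measure and use it to show that $v_S=0$. This contradicts the absence of first integrals.

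\smallskip\noindent\emph{Step 1: choice of a stratum.}
Choose an adapted pair $(\widetilde Y,\widetilde\Delta)$ over $\bar Y$ such that $\widetilde\Delta$ contains the preimage of $\Delta$ and the map $g:\widetilde Y\to\bar S$ is a morphism. Let $\Pi$ be the polar divisor of $\Omega$ on $\widetilde Y$, that is, the union of the components with $a=0$. For every divisor $w$ we have $a(w)=\ell_D(w)+w(E)\ge w(E)$. So elements of $R$ have poles only on components of $\widetilde\Delta$ with $a>0$. In particular they can be restricted to every stratum of $\Pi$.

Among $\widetilde Y$ and the strata of $\Pi$, choose a minimal one $W$ for which the restriction $R_0\to\CC(W)$ is injective. Then $g:W\to\bar S$ is surjective. Let $\Omega_W$ be the iterated residue of $\Omega$ on $W$. Its polar components are smaller strata of $\Pi$. By minimality there is a nonzero $F_0\in R_0$ vanishing on all of them.

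By \eqref{eq:local}, $v$ restricts to a rational vector field $v_W$ on $W$, and $\eta_W=\iota_{v_W}\Omega_W$ is logarithmic. The map $g$ sends $v_W$ to $v_S$.

\smallskip\noindent\emph{Step 2: an invariant measure.}
Choose a smooth open set $S^\circ\subset S$ on which $v_S$ is regular and $F_0\neq0$, and over which $g|_W$ is a submersion. Then $\Omega_W$ is holomorphic over $S^\circ$. After shrinking $S^\circ$, the measure $\mu_S=g_*|\Omega_W|^2$ has a smooth positive density on it.

Let $\varphi\in C_c^\infty(S^\circ)$ and $\psi=\varphi\circ g|_W$. Up to a constant factor,
\begin{equation}\label{eq:stokes}
\int v_S(\varphi)\,d\mu_S=\int_W\partial\psi\wedge\eta_W\wedge\overline{\Omega}_W .
\end{equation}
The integrand is $d(\psi\,\eta_W\wedge\overline\Omega_W)$ away from the poles of $\eta_W$. Let $\sigma_j$ be sections of Hermitian line bundles defining the polar components of $\eta_W$. Put $\chi_\epsilon=\prod_j\chi(\|\sigma_j\|/\epsilon)$, where $\chi$ is smooth, vanishes near $0$ and equals $1$ on $[1,\infty)$.

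The form $\partial\chi_\epsilon$ is a combination of the forms $\partial\log\|\sigma_j\|$ with uniformly bounded coefficients. So $\partial\chi_\epsilon\wedge\eta_W$ is locally a uniformly bounded multiple of a fixed logarithmic top form, whose coefficient is locally integrable. Its support shrinks to a null set as $\epsilon\to0$. By Stokes' theorem and dominated convergence, \eqref{eq:stokes} vanishes. The same holds for the conjugate vector field. Hence the local flow of $v_S$ preserves $\mu_S$.

\smallskip\noindent\emph{Step 3: integrability.}
Let $F\in F_0R_0$ and $u=\log(1+|F|^2)$. Locally on $W$, let $z_j$ define the polar components of $\Omega_W$, and let $z'_l$ define the other components of the divisor induced by $\widetilde\Delta$. For some $M$,
\[
|F|\le C\prod|z_j|\prod|z'_l|^{-M},\qquad |\Omega_W|^2\le C\prod|z_j|^{-2}\,d\mathrm{vol}.
\]
Since $u\le C_\delta|F|^\delta$ for every small $\delta>0$, we get $\int u\,d\mu_S<\infty$.

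\smallskip\noindent\emph{Step 4: the mean value argument.}
Let $P_S\subset S^\circ$ be the Borel set of points whose $v_S$-solution is an entire curve in the affine variety $S$. By Lemma \ref{lem:avoid} it contains $g(x)$ for almost every $x\in P$. Preimages of null sets under a dominant map are null, so $P_S$ has positive measure. Lemma \ref{lem:flow} gives
\[
\int_{P_S}\Big(\frac1\pi\int_{|t|<1}u(\gamma_s(t))\,d^2t-u(s)\Big)\,d\mu_S(s)=0 .
\]
The function $F\circ\gamma_s$ is entire. So $u\circ\gamma_s$ is subharmonic, with Laplacian $4|\dot F|^2/(1+|F|^2)^2$. The integrand is therefore nonnegative, and it vanishes only when $F\circ\gamma_s$ is constant. Hence $v_S(F)$ vanishes on a set of positive measure, and so it vanishes identically. This holds for all $F\in F_0R_0$, so $v_S=0$.
\end{proof}

\subsection{The proof of Theorem \ref{thm:linear}}
Apply Theorem \ref{thm:gmm} to $(\bar Y,D)$. By Lemma \ref{lem:liouville} the effective semiample divisor $E'$ has $h^0(mE')=1$ for all sufficiently divisible $m$. So $E'=0$. Thus every prime divisor of $Y'$ comes from a prime divisor of $\bar Y$ outside $E$, and $v$ is regular at its generic point. Since $Y'$ is normal, $v$ is a regular vector field on $Y'$.

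As $Y'$ is projective, $v$ lies in the Lie algebra of the algebraic group $\operatorname{Aut}^0(Y')$. Let $A$ be the Zariski closure of the one-parameter subgroup generated by $v$. It is connected and commutative. Its rational invariants are first integrals, so by Rosenlicht's theorem it has a dense orbit. The stabilizer of a point of this orbit acts trivially on $Y'$, so it is trivial. Hence $Y$ is birational to $A$, and $v$ is translation invariant.

The ratio of $\Omega$ to an invariant volume form on $A$ is a first integral, so $\Omega$ is invariant. Suppose that $A$ contains a subgroup $\GG_a$. Then $A$ is birational to $\mathbb A^1\times A/\GG_a$ with $\Omega=dz\wedge\Omega_1$, which has a double pole at $z=\infty$. This is impossible for a logarithmic form. By Chevalley's structure theorem $A$ is semi-abelian. \qed

\section{Hamiltonian Flows}\label{sec:flows}

\subsection{Linearization}

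\begin{proposition}\label{prop:linear}
Let $X$ be a variety of dimension $N$. Let $\Omega_X\ne0$ and $\beta$ be logarithmic forms of degrees $N$ and $N-2$, and let $H$ be a nonconstant rational function. Define $v$ by $\iota_v\Omega_X=dH\wedge\beta$. If $v$ has the Painlev\'e property, then it is linearizable.
\end{proposition}

\begin{proof}
We may assume that $v\neq0$. Let $f:X\dashrightarrow Z$ be defined by the field $J$ of first integrals. It contains $H$. Let $f_1,\dots,f_s$ be a transcendence basis of $J$, and put $\theta=df_1\wedge\dots\wedge df_s$. There is a unique relative top form $\Omega$ with $\Omega_X=\theta\wedge\Omega$. Since $v(f_i)=0$,
\[
d\log H\wedge\beta=\pm\,\theta\wedge H^{-1}\iota_v\Omega .
\]

Choose a model on which $f$ is a morphism and the poles of $\Omega_X$ and $d\log H\wedge\beta$ lie in an snc divisor $\Delta$. Over a suitable open subset of $Z$, the map $f$ is smooth, $\Delta$ has relative normal crossings, and the $df_i$ are a frame of $\Omega^1_Z$. There, multiplication by $\theta$ embeds $\Omega^{p}_{X/Z}(\log\Delta)$ as a subbundle of $\Omega^{p+s}_X(\log\Delta)$. So $\Omega$ and $H^{-1}\iota_v\Omega$ are logarithmic on general fibers. As $H$ is constant on fibers, so is $\iota_v\Omega$.

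By Fubini's theorem, $v$ has the Painlev\'e property on some very general fiber. It has no first integrals there, so Theorem \ref{thm:linear} applies.
\end{proof}

Taking $\Omega_X=\omega^n$ and $\beta=n\omega^{n-1}$ shows that (a) implies linearizability in Theorem \ref{thm:general}. Linearizability implies (b), and (b) implies (a). This proves Theorem \ref{thm:general}(i).

\subsection{Invariant forms of $K_2$ type}
The next lemma is a form of the familiar rigidity of regulators on $K_2$. We identify a cocharacter with the invariant vector field that it generates.

\begin{lemma}\label{lem:rigid}
Let $A$ be semi-abelian with maximal torus $T$, and let $Z'$ be a smooth variety. Let $\omega$ be a regular $A$-invariant $2$-form on $A\times Z'$ of the form \eqref{eq:K2}.
\begin{enumerate}[(i)]
\item For every primitive cocharacter $\nu$ of $T$ there is a rational function $\lambda_\nu$ on $A\times Z'$ with $\iota_\nu\omega=c\,d\log\lambda_\nu$.
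\item If all the $\lambda_\nu$ are constant, then $\omega$ is pulled back from $Z'$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The variety $A\times Z'$ is equivariantly birational to $\GG_m\times M$, where $M=A/\nu(\GG_m)\times Z'$. By invariance, $\omega=d\log z\wedge\iota_\nu\omega+\omega_M$, where $\iota_\nu\omega$ and $\omega_M$ are forms on $M$. So $\iota_\nu\omega$ is the residue of $\omega$ along $z=0$. The residue of $d\log f\wedge d\log g$ is $d\log$ of the restriction of $g^{\ord f}/f^{\ord g}$, which proves (i).

(ii) Now $\omega$ descends to a regular form $\omega_1$ on $A_0\times Z'$, where $A_0=A/T$ is an abelian variety. We can recover $\omega_1$ by pulling $\omega$ back along a general rational section of $A\to A_0$. So $\omega_1$ has the form \eqref{eq:K2}. Let $\omega_0$ be the restriction of $\omega_1$ to a general slice $\{a\}\times Z'$, pulled back to $A_0\times Z'$. It also has the form \eqref{eq:K2}, with the same $c$.

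The class of $\omega_1-\omega_0$ lies in $H^2(A_0)\oplus\big(H^1(A_0)\otimes H^1(Z')\big)$, so it has weights at most $3$. Restrict it to an open set $U$ on which all the functions in the two presentations are invertible. There the class of $c^{-1}(\omega_1-\omega_0)$ is real and lies in $F^2$. In any mixed Hodge structure $F^2\cap\overline{F^2}\cap W_3=0$. So the class vanishes on $U$. Since the form is logarithmic, $\omega_1=\omega_0$.
\end{proof}

\subsection{The proof of Theorems \ref{thm:main} and \ref{thm:general}}
By Proposition \ref{prop:K2} it remains to prove Theorem \ref{thm:general}(ii). Since $H\in B$, condition (c) implies (b). Assume (a), and put $v=v_H$.

By Proposition \ref{prop:linear} we may replace $X$ by a semi-abelian scheme $f:\cA\to Z$, say of relative dimension $k$. This replaces $J$ by a finite extension. It does not change $\trdeg B$, because the minimal polynomial of a Casimir function has Casimir coefficients. The poles of $\omega$ and the zeros of $\omega^n$ are invariant under the flow, so they do not dominate $Z$. After shrinking $Z$, the form $\omega$ is symplectic on $\cA$ and $Z$ is a smooth Poisson variety. We have $\trdeg J=2n-k$, and we must show that $\trdeg B=k$.

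\smallskip\noindent\emph{Step 1: the fibers are isotropic.}
Let $A$ be a very general fiber. The form $\omega|_A$ is $v$-invariant, hence $A$-invariant, and $\iota_v\omega|_A=dH|_A=0$. Apply Lemma \ref{lem:rigid} with $Z'$ a point. We get $c\,v(\log\lambda_\nu)=\omega(\nu,v)=0$. So $\lambda_\nu$ is a first integral on $A$, and it is constant. Hence $\omega|_A=0$.

Let $\pi_Z$ be the Poisson tensor of $Z$. For $\theta\in T_z^*Z$, the vector field $\omega^{-1}(f^*\theta)$ along the fiber $A_z$ is vertical exactly when $\theta\in\ker\pi_Z$. By isotropy every vertical vector is obtained in this way, so $\pi_Z$ has corank $k$. These vector fields are linear combinations of Hamiltonian fields of first integrals. So they commute with $v$, and hence they are translation invariant. We obtain isomorphisms
\begin{equation}\label{eq:conormal}
\operatorname{Lie}A_z\simeq\ker\pi_Z(z),\qquad \xi\mapsto\theta_\xi,\quad\text{where }\iota_\xi\omega=f^*\theta_\xi .
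\end{equation}
In particular the Hamiltonian vector fields of $B$ are vertical and translation invariant.

\smallskip\noindent\emph{Step 2: the pair $(A_z,v)$ is constant along the symplectic leaves of $Z$.}
This is the usual argument with period lattices \cite{Dui,DD}. Let $\xi$ be a local section of the period lattice $\ker(\exp:\operatorname{Lie}A_z\to A_z)$. Its time-one flow is the identity and takes $\omega$ to $\omega+f^*d\theta_\xi$. So $\theta_\xi=dI_\xi$ locally, and $I_\xi$ is a Casimir function.

The lattice spans $\operatorname{Lie}A_z$ over $\CC$, so we can choose a frame $\xi_1,\dots,\xi_k$ from it. Every local Casimir function, including $H$ and each $I_\xi$, is a function of $I_{\xi_1},\dots,I_{\xi_k}$. Hence the coordinates of $v$ and of all lattice vectors in this frame are constant along leaves.

After a further finite cover we may assume that the torus of $\cA$ is split and that its abelian quotient has a polarization and a level structure. Such semi-abelian schemes have a quasi-projective fine moduli space, namely a fiber power of the dual universal abelian variety. The classifying morphism from $Z$ is locally determined by the period lattice, so it is constant along leaves.

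\smallskip\noindent\emph{Step 3: the leaves are algebraic.}
Let $Z'\subset Z$ be a very general level set of $B$. It is tangent to all Hamiltonian vector fields on $Z$. By Section \ref{sec:level}, every rational function on $Z'$ that is constant along leaves is constant. So Step 2 gives $\cA|_{Z'}=A\times Z'$, with $v$ a fixed element of $\operatorname{Lie}A$ generating a dense subgroup.

The restriction $\omega'$ of $\omega$ to $A\times Z'$ is of $K_2$ type. It is $v$-invariant, hence $A$-invariant. By \eqref{eq:conormal}, the form $c\,d\log\lambda_\nu=\iota_\nu\omega'$ comes from $Z'$ and vanishes on leaves. So each $\lambda_\nu$ is constant. By Lemma \ref{lem:rigid}, $\omega'$ is pulled back from $Z'$.

This means that all the forms $\theta_\xi$ vanish on $Z'$. Hence $\trdeg B=\operatorname{codim}Z'\ge k$. The opposite inequality holds because $\pi_Z$ has corank $k$. \qed

\section{Particular Cases}\label{sec:cases}

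\subsection{The whole moduli space}
Let $b>0$. Let $Z_{\partial\Sigma}$ be the field generated by class functions of the boundary holonomies, and let $2n$ be the dimension of a general leaf.

\begin{corollary}
Let $H$ be a rational function on $\cM^G_\Sigma$ that is not a Casimir function and whose flow has the Painlev\'e property. Then the chain $Z_{\partial\Sigma}\subset B\subset J\subset\CC(\cM^G_\Sigma)$ satisfies the balance of dimensions of \cite{AR}:
\[
\trdeg B+\trdeg J-2\trdeg Z_{\partial\Sigma}=2n .
\]
\end{corollary}

\begin{proof}
By Fubini's theorem the Painlev\'e property holds on a very general leaf, where Theorem \ref{thm:main} applies. Both $J$ and $B$ are fields of constants of derivations, so they commute with the extension of scalars that gives this leaf.
\end{proof}

\subsection{Complete flows}

\begin{corollary}\label{cor:complete}
Let $H$ be a nonconstant regular function on a phase space $X\subset\cM^G_\Sigma$, and suppose that its flow is defined for all complex time. Then the semi-abelian varieties of Theorem \ref{thm:main} are algebraic tori. Along a general solution, every regular function on $\cM^G_\Sigma$ is a finite sum of exponentials $\sum c_je^{\kappa_jt}$.
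\end{corollary}

\begin{proof}
Let $A$ be a very general fiber and $F\in\cO[\cM^G_\Sigma]$. Suppose that $F$ has a polar divisor in $A$, and take the orbit through a general point of this divisor. The orbit is Zariski dense, so it is a solution of the original system, and $F$ has a pole along it. This contradicts completeness. So $F$ is regular on $A$.

These functions generate $\CC(A)$. Hence the homomorphism $A\to\Spec\cO(A)$ is birational, so $A$ is affine, and it is a torus. Each $F$ is then a finite sum of characters of $A$. Both conclusions spread out to general fibers.
\end{proof}

\subsection{Torus with one boundary component, $G=SL(2,\CC)$}
In trace coordinates the leaves are the surfaces $x^2+y^2+z^2-xyz=\kappa$. Put $w=2z-xy$. Then $\{x,y\}=-w/2$ and
\[
w^2=(x^2-4)(y^2-4)+4\kappa-16 .
\]
Take $\kappa$ general. The Hamiltonian $H=x$ is the curve Hamiltonian of \cite{AR}, and its general level set is a torus $\GG_m$.

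For $H=x+y$ we get $4\dot x^2=w^2$, where $w^2$ is a quartic polynomial in $x$ on each level set. The solutions are elliptic functions. So abelian varieties do occur in Theorem \ref{thm:main}.

For $H=x+y^2$ the general level set has genus two. This system is Liouville integrable, but it does not have the Painlev\'e property. So the second half of (c) cannot be omitted.

\subsection{Log-canonical brackets and cluster varieties}
Consider the torus $(\CC^*)^N$ with the bracket $\{x_i,x_j\}=c_{ij}x_ix_j$, and let $H$ be any nonconstant rational function. Put $\Omega_X=\bigwedge d\log x_i$, and let $\beta$ be its contraction with the Poisson tensor. Proposition \ref{prop:linear} shows that the Painlev\'e property is equivalent to linearizability, for arbitrary complex $c_{ij}$.

If the $c_{ij}$ are rational, the symplectic leaves are cosets of subtori and their forms are of $K_2$ type. Theorem \ref{thm:general}(ii) then applies on them. This covers all rational Hamiltonians on the general leaves of cluster Poisson varieties \cite{FG09}.

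\subsection{The hypotheses are needed}\label{sec:sharp}
Take $\CC^4$ with $\omega=dp\wedge dq+de\wedge ds$ and
\[
H=e+\tfrac12p^2-2q^3-sq .
\]
The flow is the first Painlev\'e equation $q''=6q^2+s$, so all its solutions are meromorphic. These solutions satisfy no first order algebraic differential equation over $\CC(s)$ \cite{Nis}. Hence $J=\CC(H)$, and the system is not superintegrable. Here $\omega$ is not logarithmic.

Now take a nondegenerate log-canonical bracket on $(\CC^*)^4$ with $c_{12},c_{13},c_{14}$ linearly independent over $\QQ$, and let $H=x_1$. The flow is linear, but its general orbit is dense in a three-dimensional torus. Again $J=\CC(H)$. Here $\omega$ is logarithmic but not of $K_2$ type, so part (ii) of Theorem \ref{thm:general} does not extend to all logarithmic forms.

\section{Conclusion}

\subsection{Polynomial integrals and classification}
The first integrals produced by Theorem \ref{thm:main} are rational functions. We have not shown that for regular $H$ they can be chosen regular, as the definition of an affine superintegrable system in \cite{AR} requires. We also do not list the Hamiltonians that satisfy the theorem. In view of Corollary \ref{cor:complete}, it is natural to ask whether, for every $G$, each regular Hamiltonian with a complete flow is a function of the holonomies along a multicurve.

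\subsection{The role of abundance}
Lemmas \ref{lem:finite}--\ref{lem:liouville} show, without the minimal model program, that the Painlev\'e property forces $K_{\bar Y}+D$ to have Kodaira dimension zero on a very general level set. Theorem \ref{thm:gmm} enters only to contract $E$ afterwards. It would be interesting to obtain this contraction directly from the flow.

\end{document}
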